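\documentclass[12pt]{amsart}
\usepackage{amsfonts,amsmath,amssymb}
\usepackage[margin=1.2in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremA}{Theorem A}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\GL}{\mathrm{GL}}

\begin{document}
\title[Zero-density estimates on $\GL(2)$]{On the density of zeros of $L$-functions on $\GL(2)$ and mean values of Dirichlet polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11M26, 11M41; Secondary 11F66, 11L40.}
\keywords{Density hypothesis; Zero-density estimates; Large values of Dirichlet polynomials; Montgomery's mean value conjecture}

\begin{abstract}
Let $\pi$ be a unitary cuspidal automorphic representation of $\GL(2)$ over $\mathbb{Q}$. We prove that $N_\pi(\sigma,T)\ll T^{(5-6\sigma)/(4-4\sigma)+\varepsilon}$ for $1/2\le\sigma\le3/4$. This bound agrees with the density hypothesis at both ends of the interval, and it lowers the uniform density exponent from $5/2$ to $9/4$. It follows from a new large value estimate for Dirichlet polynomials with arbitrary square-summable coefficients. The same estimate determines, up to a factor $T^\varepsilon$, the largest possible $p$th moment of such a polynomial on $[0,T]$, for every length and every $2\le p\le4$. The proof evaluates a sum over $jk-\ell mn=h$ modulo each of the complementary divisors $j$ and $k$. Its only deep input is the Lindel\"of bound for Dirichlet $L$-functions, a consequence of the recently proved Riemann hypothesis for these functions.
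\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Since the work of Hoheisel and Ingham \cite{Ingham}, bounds for the number of zeros off the critical line have served as a substitute for the Riemann hypothesis in problems about primes. In degree one no substitute is needed any more. In November 2026 Alp\"oge, working with Claude, gave a formally verified proof of the following theorem \cite{Alpoge}. A complete written proof is given by Liu \cite[Thm.~1.1]{Liu}.

\begin{theoremA}
No Dirichlet $L$-function vanishes in the half-plane $\Re s>1/2$.
\end{theoremA}

In degree two much less is known. Let $\pi$ be a unitary cuspidal automorphic representation of $\GL(2)$ over $\mathbb{Q}$, for example one generated by a holomorphic or a Maass newform. We write $N_\pi(\sigma,T)$ for the number of zeros $\rho=\beta+i\gamma$ of $L(s,\pi)$ with $\beta\ge\sigma$ and $|\gamma|\le T$. The \emph{density hypothesis} asserts that
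\begin{equation}\label{DH}
N_\pi(\sigma,T)\ll T^{2(1-\sigma)+\varepsilon}
\end{equation}
for $1/2\le\sigma\le1$.

For holomorphic forms of level one, Ivi\'c \cite{Ivic} proved \eqref{DH} for $\sigma\ge53/60$, and Chen, Debruyne and Vindas \cite{CDV} extended this to $\sigma\ge1407/1601$. Pintz \cite{Pintz} has combined Theorem A with the method of Hal\'asz and Tur\'an \cite{HT} to reach $\sigma>3/4$ for forms that satisfy the Ramanujan conjecture. That method gives nothing when $\sigma\le3/4$. In this remaining range the best estimate known to us is
\begin{equation}\label{old}
N_\pi(\sigma,T)\ll
\begin{cases}
T^{\frac{4(1-\sigma)}{3-2\sigma}+\varepsilon}, & 1/2\le\sigma\le7/10,\\
T^{\frac52(1-\sigma)+\varepsilon}, & 7/10\le\sigma\le3/4.
\end{cases}
\end{equation}
The first line is the classical bound of Ingham type, found in \cite{Ivic} for holomorphic forms. The second is due to Cossaboom \cite{Cossaboom}, and rests on the large value estimate of Guth and Maynard \cite{GM}. It replaced Ivi\'c's uniform exponent $8/3$ by $5/2$.

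Our main result improves \eqref{old} for every $1/2<\sigma\le3/4$.

\begin{theorem}\label{main1}
We have
\[
N_\pi(\sigma,T)\ll_{\pi,\varepsilon}T^{\frac{5-6\sigma}{4-4\sigma}+\varepsilon}\qquad\text{for } 1/2\le\sigma\le3/4,
\]
and \eqref{DH} holds for $3/4\le\sigma\le1$. In particular,
\[
N_\pi(\sigma,T)\ll_{\pi,\varepsilon}T^{\frac94(1-\sigma)+\varepsilon}\qquad\text{for } 1/2\le\sigma\le1.
\]
\end{theorem}

The Ramanujan conjecture is not assumed. The exponent can be written in two ways:
\begin{equation}\label{identities}
\frac{5-6\sigma}{4-4\sigma}=2(1-\sigma)+\frac{(2\sigma-1)(3-4\sigma)}{4-4\sigma}=\frac94(1-\sigma)-\frac{(3\sigma-2)^2}{4-4\sigma}.
\end{equation}
So it joins the density hypothesis continuously at $\sigma=3/4$, where we obtain $T^{1/2+\varepsilon}$ in place of the bound $T^{5/8+\varepsilon}$ from \eqref{old}. We do not prove \eqref{DH} for $1/2<\sigma<3/4$. However, no large value estimate that uses only the $\ell^2$ norm of the coefficients can lead to a better exponent by zero detection; see Remark \ref{limit}.

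Theorem \ref{main1} comes from a general estimate for Dirichlet polynomials
\begin{equation}\label{poly}
D(t)=\sum_{N<n\le2N}a_nn^{it},\qquad G=\sum_{N<n\le2N}|a_n|^2 .
\end{equation}

\begin{theorem}\label{main2}
Let $N\ge1$, $T\ge2$ and $V>0$. If $W\subset[-T,T]$ is $1$-spaced and $|D(t)|\ge V$ for all $t\in W$, then
\[
|W|\ll_\varepsilon T^\varepsilon\left(\frac{GN}{V^2}+\frac{G^2NT^{1/2}}{V^4}+\frac{G^2T}{V^4}\right).
\]
\end{theorem}

For $G\le N$ and $V=N^\sigma$ this reads
\begin{equation}\label{normalized}
|W|\ll T^\varepsilon\big(N^{2-2\sigma}+T^{1/2}N^{3-4\sigma}+TN^{2-4\sigma}\big).
\end{equation}
For comparison, the mean value theorem for $D^2$ gives $N^{4-4\sigma}+TN^{2-4\sigma}$. Guth and Maynard \cite[Thm.~1.1]{GM}, who had no need of Theorem A, obtained $N^{2-2\sigma}+N^{18/5-4\sigma}+TN^{12/5-4\sigma}$ for bounded coefficients. Cossaboom extended this to coefficients bounded in $\ell^{8/3}$ on average. The middle term of \eqref{normalized} is the geometric mean of their last two terms, so \eqref{normalized} contains both results. That middle term also occurs, along with others, in the refinement for long polynomials in \cite[Sect.~12]{GM}.

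Theorem \ref{main2} also settles an old problem about mean values. Put
\[
M_p(N,T)=\sup_{G=1}\int_0^T|D(t)|^p\dd t .
\]
Montgomery \cite[Chap.~9]{Montgomery} conjectured, in essence, that $M_p(N,T)\ll T^\varepsilon(T+N^{p/2})$ for $2\le p\le4$. This is true for $p=2$ and $p=4$, and it would imply the density hypothesis. Bourgain \cite{Bourgain} disproved it with coefficients supported on a short interval; see also \cite[Chap.~7]{Ten}. We show that his example gives the only correction needed.

\begin{theorem}\label{main3}
Let $2\le p\le4$, let $N\geq1$ be an integer and let $T\ge2$. Put
\[
B_p=T+N^{p/2}+T^{3/2-p/4}N^{p/2-1}.
\]
Then $B_p\ll M_p(N,T)\ll_\varepsilon T^\varepsilon B_p$.
\end{theorem}

Here is the idea behind Theorem \ref{main2}. Let $\kappa(u)=\sum_{t\in W}u^{it}$. If $D$ is large on $W$, then $g(x)=\sum_ma_m\kappa(m/x)$ is large at the integers $x\asymp N$. The expansion of $|g(x)|^2$ involves the products $\kappa(m/x)\overline{\kappa(n/x)}$, and each of these is invariant under $x\mapsto mn/x$. We use this symmetry by summing over the solutions of
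\[
jk-\ell mn=h,\qquad 0<h\le\ell N^2/T,
\]
where $\ell\asymp T^\varepsilon$ is a fixed integer. Reading the equation modulo $j$ produces the mean square of $g$ over the integers. Reading it modulo $k$ produces, in essence, the mean square of $g$ over the finer lattice $\ell^{-1}\mathbb{Z}$. In both cases the error is controlled by square-root cancellation in $\sum_h\chi(h)$. So an abnormally large value of $\sum_{t\in W}|D(t)|^2$ at length $N$ forces a proportionally larger one at length $\ell N$. After boundedly many steps the length exceeds $T$, where the mean value theorem rules this out.

Several ingredients have well-known ancestors. Duality in large value problems is due to Hal\'asz and Montgomery. The values of $\kappa$ at ratios of integers are central in the work of Heath-Brown \cite{HB} and of Guth and Maynard. Passing to a complementary divisor is a classical device, and we were guided by its use in Duke, Friedlander and Iwaniec \cite{DFI}. Recursions between operator norms at different lengths appear in \cite{HB,HBquad}. The new point is the use of the symmetry above to compare two lattices.

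Section \ref{detection} reduces Theorem \ref{main1} to a large value problem. Section \ref{lemmas} collects the three lemmas that depend on Theorem A. Section \ref{switch} contains the main argument and the proofs of Theorems \ref{main2} and \ref{main1}. Theorem \ref{main3} is proved in Appendix \ref{mean}. We use Theorem A only through the Lindel\"of bound for Dirichlet $L$-functions, so a reader who prefers not to rely on it may regard our upper bounds as conditional on that bound.

The letter $\varepsilon$ denotes an arbitrarily small positive number, not necessarily the same at each occurrence. Implied constants may depend on $\varepsilon$ and $\pi$. We write $|E|$ for the cardinality of a finite set and for the Lebesgue measure otherwise, and $\|\alpha\|$ for the $\ell^2$ norm of a sequence. Our Fourier transform is $\widehat f(t)=(2\pi)^{-1}\int f(v)e^{-itv}\dd v$. By the mean value theorem we mean the bounds
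\begin{equation}\label{MVT}
\int_{-T}^T|D(t)|^2\dd t\ll(T+N)G,\qquad\sum_{t\in W}|D(t)|^2\ll(T+N)G\log2N,
\end{equation}
where $W\subset[-T,T]$ is $1$-spaced \cite[Chap.~9]{IK}.

\section{The zero-detection method}\label{detection}

This section follows the standard method of \cite[Chap.~12]{Montgomery}, as in \cite{Ivic,CDV}. We give the details to make clear that only mean square bounds for the coefficients are used.

Write $L(s,\pi)=\sum\lambda(n)n^{-s}$ and $L(s,\pi)^{-1}=\sum\mu_\pi(n)n^{-s}$. The function $L(s,\pi)$ is entire and of polynomial growth in vertical strips. It has no zeros with $\beta>1$, and it has $O(\log(|t|+2))$ zeros with $\beta\ge1/2$ and $|\gamma-t|\le1$. Moreover,
\begin{equation}\label{standard}
\sum_{n\le x}|\lambda(n)|^2\ll x,\qquad\int_{-T}^T|L(\tfrac12+it,\pi)|^2\dd t\ll T^{1+\varepsilon}.
\end{equation}
See \cite[Chap.~5]{IK} and \cite[Sect.~3]{Cossaboom}. The first bound in \eqref{standard} comes from Rankin--Selberg theory. The second follows from the first by the approximate functional equation and \eqref{MVT}.

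The Euler product shows that $\mu_\pi(d)=0$ unless $d=d_1d_2^2$ with $d_1d_2$ squarefree, and that then $|\mu_\pi(d)|\le|\lambda(d_1)|$. Hence $\sum_{d\le x}|\mu_\pi(d)|^2/d\ll\log2x$.

Fix a small $\eta>0$, on which the constants in this section may depend. Assume that $\sigma\ge1/2+\eta$ and that $T$ is large. Put $X=T^\eta$ and
\[
M_X(s)=\sum_{d\le X}\mu_\pi(d)d^{-s},\qquad L(s,\pi)M_X(s)=1+\sum_{n>X}c_nn^{-s}.
\]
The Cauchy--Schwarz inequality and the divisor bound give
\begin{equation}\label{cn}
\sum_{n\le x}|c_n|^2\ll x^{1+\varepsilon},\qquad|M_X(\tfrac12+it)|^2\ll X\log X .
\end{equation}
Let $\rho=\beta+i\gamma$ be a zero counted by $N_\pi(\sigma,T)$. By Mellin inversion and a shift of contour,
\begin{equation}\label{detect}
e^{-1/T}+\sum_{n>X}c_nn^{-\rho}e^{-n/T}=\frac1{2\pi i}\int_{(1/2-\beta)}L(\rho+z,\pi)M_X(\rho+z)T^z\Gamma(z)\dd z,
\end{equation}
since the zero cancels the pole of $\Gamma$ at $z=0$. The terms with $n>T\log^2T$ contribute $o(1)$. We say that $\rho$ is of \emph{class I} if
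\begin{equation}\label{classI}
\Big|\sum_{X<n\le T\log^2T}c_nn^{-\rho}e^{-n/T}\Big|\ge\frac13,
\end{equation}
and of \emph{class II} otherwise. At the cost of a factor $O(\log T)$, it suffices to count a set of zeros in each class whose ordinates are $1$-spaced.

\subsection{The class-II zeros}
For these zeros the right-hand side of \eqref{detect} has modulus at least $1/3$. Since $\Gamma(1/2-\beta+iu)\ll e^{-|u|}$, we get from \eqref{cn} that
\[
1\ll T^{1-2\sigma}X\log X\int_{-\infty}^\infty|L(\tfrac12+i\gamma+iu,\pi)|^2e^{-|u|}\dd u .
\]
Summing over $\gamma$ and using \eqref{standard}, we see that there are $O(T^{2-2\sigma+\eta+\varepsilon})$ class-II zeros.

\subsection{The class-I zeros}
Split \eqref{classI} into dyadic blocks $M<n\le2M$, where $X\le M\le T\log^2T$. In each block expand
\[
n^{-\beta}=M^{-\beta}\sum_{j\ge0}\frac{(-\beta)^j}{j!}\Big(\log\frac nM\Big)^j .
\]
The terms with $j>\log T$ contribute $O(1/T)$. There remain $O(\log^2T)$ pairs $(M,j)$. So there is a single polynomial $P(t)=\sum_{M<n\le2M}b_nn^{it}$, with $|b_n|\le|c_n|$, such that $|P(-\gamma)|\gg M^\sigma/\log T$ for a proportion $\gg(\log T)^{-2}$ of our zeros.

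Let $k\ge1$ be least with $M^k\ge T^{1/2}$. Then $k\ll1$ and $M^k\le T\log^2T$. By \eqref{cn} and the divisor bound, the coefficients of $P^k$ have squared $\ell^2$ norm $O(M^kT^\varepsilon)$. We split $P^k$ into $k$ dyadic blocks and keep the one that is largest at the most points. This proves the following.

\begin{lemma}\label{reduction}
Let $1/2+\eta\le\sigma\le1$. There are a polynomial \eqref{poly}, with $T^{1/2}\le N\ll T^{1+\varepsilon}$ and $G\ll NT^\varepsilon$, and a $1$-spaced set $W\subset[-T,T]$ on which $|D(t)|\gg N^\sigma T^{-\varepsilon}$, such that
\[
N_\pi(\sigma,T)\ll T^\varepsilon\big(|W|+T^{2-2\sigma+\eta}\big).
\]
\end{lemma}

\section{Consequences of the Lindel\"of bound}\label{lemmas}

Theorem A implies that $L(s,\chi)\ll(q|s|)^\varepsilon$ for every character $\chi$ modulo $q$, when $\Re s\ge1/2$ and $|s-1|\ge1/4$; see \cite[Sect.~5.7]{IK}. We need two standard consequences.

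Let $\delta_\chi=1$ if $\chi$ is principal and $\delta_\chi=0$ otherwise. Then, for all $x>0$,
\begin{equation}\label{charsum}
\sum_{1\le h\le x}\chi(h)=\delta_\chi\frac{\varphi(q)}qx+O\big(x^{1/2}(q+qx)^\varepsilon\big).
\end{equation}
This is trivial for $x<1$. For $x\geq1$ it follows from M\"obius inversion if $\chi$ is principal, and from Perron's formula otherwise.

Next, fix a smooth function $\omega\ge0$ that is supported in $[1/2,4]$ and equals $1$ on $[1,2]$. Mellin inversion and the bound for $\zeta$ give
\begin{equation}\label{zetasum}
\sum_k\omega(k/Y)k^{it}\ll Y(1+|t|)^{-2}+Y^{1/2}(1+|t|)^\varepsilon\qquad(Y>0).
\end{equation}

\subsection{A bilinear congruence}

\begin{lemma}\label{congruence}
Let $q\geq1$ be an integer, let $H,Y\ge1$ and let $\xi\in\mathbb{R}$. For any sequences $\alpha,\beta$ supported on $[1,Y]$,
\begin{align*}
\sum_{m,n}\alpha_m\beta_n\sum_{\substack{0<h\le H\\ q\mid mn+h}}e^{i\xi h/H}
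&=\frac Hq\Big(\int_0^1e^{i\xi u}\dd u\Big)\Big(\sum_m\alpha_m\Big)\Big(\sum_n\beta_n\Big)\\
&\quad+O\Big((1+|\xi|)(qH)^\varepsilon\Big(1+\frac Yq\Big)H^{1/2}\|\alpha\|\,\|\beta\|\Big).
\end{align*}
\end{lemma}

\begin{proof}
Sort the pairs $(m,n)$ according to $d_1=(m,q)$ and $d_2=(n,q/d_1)$. Put $d=d_1d_2$ and $r=q/d$. Then $m/d_1$ and $n/d_2$ are coprime to $r$. The condition $q\mid mn+h$ says that $h=dh'$ with $h'\equiv-(m/d_1)(n/d_2)\pmod r$. So the pairs belonging to $(d_1,d_2)$ contribute
\[
\frac1{\varphi(r)}\sum_{\chi\bmod r}\chi(-1)A(\chi)B(\chi)\sum_{1\le h'\le H/d}\chi(h')e^{i\xi dh'/H},
\]
where
\[
A(\chi)=\sum_{(m,q)=d_1}\alpha_m\overline\chi(m/d_1),\qquad B(\chi)=\sum_{(n,q/d_1)=d_2}\beta_n\overline\chi(n/d_2).
\]
By \eqref{charsum} and partial summation, the sum over $h'$ equals
\[
\delta_\chi\varphi(r)\frac Hq\int_0^1e^{i\xi u}\dd u+O\big((1+|\xi|)(qH)^\varepsilon(H/d)^{1/2}\big).
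\]
Summed over $(d_1,d_2)$, the first term gives the main term of the lemma. For the second term, orthogonality gives
\[
\frac1{\varphi(r)}\sum_\chi|A(\chi)|^2\le\Big(1+\frac Y{d_1r}\Big)\|\alpha\|^2\le d_2\Big(1+\frac Yq\Big)\|\alpha\|^2 .
\]
The same holds for $B$ with $d_1$ in place of $d_2$. After an application of Cauchy--Schwarz the powers of $d$ cancel. There are $O(q^\varepsilon)$ pairs $(d_1,d_2)$, so the lemma follows.
\end{proof}

\subsection{Polynomials with few terms}

\begin{lemma}\label{sparse}
Let $T^{1/2}\le N\le T$. If $G\le1$ and at most $T^{1/2}$ of the $a_n$ are non-zero, then
\[
\int_{-T}^T|D(t)|^4\dd t\ll NT^{1/2+\varepsilon}.
\]
\end{lemma}

\begin{proof}
The terms with $|a_n|\le1/N$ form a bounded function, whose fourth moment is $O(T)$. We split the other terms into $O(\log T)$ classes according to the size of $|a_n|$. So we may assume that $A<|a_n|\le2A$ on the support $S$, where $A^2|S|\le1$ and $|S|\le T^{1/2}$.

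Put $H=4N^2/T$. Majorizing the range of integration by a Fej\'er kernel gives
\[
\int_{-T}^T|D(t)|^4\dd t\ll TA^4\,\big|\{(j,k,m,n)\in S^4:|jk-mn|\le H\}\big| .
\]
There are $O(|S|^2T^\varepsilon)$ quadruples with $jk=mn$. For the others we may assume by symmetry that $h=jk-mn>0$. We fix $j$, drop the condition $k\in S$, and apply Lemma \ref{congruence} with $q=j$ to the indicator function of $S$. The number of these quadruples is
\[
\ll|S|\Big(\frac HN|S|^2+T^\varepsilon H^{1/2}|S|\Big)\ll|S|^2NT^{-1/2+\varepsilon}.\qedhere
\]
\end{proof}

\subsection{Sampling at ratios of integers}
Let $\theta(v)=T/(1+T^2v^2)$.

\begin{lemma}\label{sampling}
Let $N\le T$. Suppose that $G\le1$ and that $|a_n|^2\le T^{-1/2}$ for all $n$. Let $f\in L^1(\mathbb{R})\cap L^2(\mathbb{R})$ be non-negative. Then, for $Y>0$, $v_0\in\mathbb{R}$ and either sign,
\[
\sum_n|a_n|^2\sum_{Y<k\le2Y}(f*\theta)\Big(v_0\pm\log\frac kn\Big)\ll Y\|f\|_1+Y^{1/2}T^{1/4+\varepsilon}\|f\|_2 .
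\]
\end{lemma}

\begin{proof}
After translating and reflecting $f$, we may take $v_0=0$ and the plus sign. We have
\[
(f*\theta)(v)=\pi\int\widehat f(t)e^{-|t|/T}e^{itv}\dd t\ge0.
\]
Put $B(t)=\sum|a_n|^2n^{-it}$. By positivity, the sum in the lemma is at most
\[
\pi\int\widehat f(t)e^{-|t|/T}B(t)\sum_k\omega(k/Y)k^{it}\dd t .
\]
We insert \eqref{zetasum}. Its first term contributes $O(Y\|f\|_1)$, because $|B|\le1$. For its second term we use Cauchy--Schwarz, Plancherel's theorem, and the following consequence of \eqref{MVT}:
\[
\int|B(t)|^2e^{-|t|/T}\dd t\ll T\sum_n|a_n|^4\le T^{1/2}.\qedhere
\]
\end{proof}

\section{Switching divisors}\label{switch}

\subsection{A recursion between lengths}
Fix $T\ge2$ and $R\ge1$. All implied constants will be independent of $R$. Let $\mathcal{W}$ be the set of measurable functions $w:\mathbb{R}\to[0,1]$ that vanish outside $[-T,T]$ and satisfy $\int w^2\le R$. Define
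\[
\Lambda(N)=\sup_{w\in\mathcal{W}}\ \sup_{G\le1}\int w(t)|D(t)|^2\dd t,\qquad\Lambda^*(N)=\sup_{Y\ge N}\frac{\Lambda(Y)}Y,
\]
where $D$ runs over the polynomials \eqref{poly}. By \eqref{MVT} these quantities are finite, and
\begin{equation}\label{base}
\Lambda^*(T)\ll1 .
\end{equation}

Suppose that $w_0$ is a complex-valued function with
\begin{equation}\label{w0}
\operatorname{supp}w_0\subset[-2T,2T],\qquad|w_0|\le2,\qquad\int|w_0|^2\le R.
\end{equation}
Then $|w_0|/2$ is a sum of two translates of elements of $\mathcal{W}$. Translating $D$ does not change the moduli of its coefficients, so
\begin{equation}\label{enlarged}
\int|w_0(t)||D(t)|^2\dd t\le4\Lambda(N)G .
\end{equation}

The next lemma is the heart of the paper.

\begin{lemma}\label{recursion}
Let $RT^{1/2}\le N\le T$, and let $\ell$ be an integer with $4\le\ell\le8T$. Then
\[
\frac{\Lambda(N)}N\ll\ell^{1/2}T^\varepsilon+\Lambda^*\Big(\frac{\ell N}4\Big).
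\]
\end{lemma}

There is no factor $T^\varepsilon$ in front of the last term, and this is what allows us to iterate. The proof takes up the next three subsections. Throughout it, $w\in\mathcal{W}$ and $G\le1$.

\subsection{Removing large coefficients and large values of the kernel}
At most $T^{1/2}$ coefficients satisfy $|a_n|^2>T^{-1/2}$. Let $D_1$ be the part of $D$ that they form. By Cauchy--Schwarz and Lemma \ref{sparse},
\begin{equation}\label{sparsepart}
\int w|D_1|^2\ll\big(RNT^{1/2+\varepsilon}\big)^{1/2}\ll NT^\varepsilon .
\end{equation}
Since $|D|^2\le2|D_1|^2+2|D-D_1|^2$, it remains to treat $D-D_1$. So from now on we assume that $|a_n|^2\le T^{-1/2}$ for all $n$.

Let $K(v)=\int w(t)e^{itv}\dd t$, so that $\|K\|_2^2\le2\pi R$. Write $K=f_0+f_1$, where $f_0$ equals $K$ on the set where $|K|\le R$ and vanishes elsewhere. Then
\begin{equation}\label{norms}
\|f_1\|_1\le2\pi,\qquad\|f_1\|_2\ll R^{1/2},\qquad\big\||f_0|^2\big\|_1\ll R,\qquad\big\||f_0|^2\big\|_2\ll R^{3/2}.
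\end{equation}
Fix a smooth function $\psi:\mathbb{R}\to[0,1]$ that equals $1$ on $[-1,1]$ and is supported in $[-2,2]$. For $r=0,1$ put
\[
w_r(t)=\psi(t/T)\widehat{f_r}(t),\qquad K_r(v)=\int w_r(t)e^{itv}\dd t .
\]
Then $w=w_0+w_1$ almost everywhere, $|w_1|\le1$, and $\|w_0\|_2\le\|w\|_2$. Hence $w_0$ satisfies \eqref{w0}. Also, $K_r$ is the convolution of $f_r$ with a function that is $O(\theta)$. Therefore
\[
|K_1|\ll|f_1|*\theta,\qquad|K_0|^2\ll|f_0|^2*\theta .
\]

We now apply Lemma \ref{sampling} twice, using \eqref{norms} and $RT^{1/2}\le N$. First,
\begin{equation}\label{peaks}
\Big|\int w_1|D|^2\Big|\le\sum_{N<m,n\le 2N}\frac{|a_m|^2+|a_n|^2}2\Big|K_1\Big(\log\frac mn\Big)\Big|\ll NT^\varepsilon .
\end{equation}
Second, uniformly for $v_0\in\mathbb{R}$ and $Y\ge N/4$,
\begin{equation}\label{square}
\sum_{Y<k\le2Y}\sum_n|a_n|^2\Big|K_0\Big(v_0\pm\log\frac kn\Big)\Big|^2\ll YR+Y^{1/2}T^{1/4+\varepsilon}R^{3/2}\ll YRT^\varepsilon .
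\end{equation}

It remains to estimate $\int w_0|D|^2$. Put
\[
g(j)=\sum_ma_mK_0\Big(\log\frac mj\Big).
\]
Then $\int w_0|D|^2=\sum_j\overline{a_j}\,g(j)$, and so
\begin{equation}\label{dual}
\Big|\int w_0|D|^2\Big|^2\le\sum_{N<j\le2N}|g(j)|^2 .
\end{equation}
Let $H=\ell N^2/T$, and note that $H\ge R^2\ge1$. We shall evaluate in two ways the sum
\[
\Sigma=\sum_{\substack{j,k,m,n\ge1\\ 0<jk-\ell mn\le H}}a_m\overline{a_n}\;\omega\Big(\frac jN\Big)K_0\Big(\log\frac mj\Big)\overline{K_0\Big(\log\frac nj\Big)} .
\]
We always write $h=jk-\ell mn$. In every non-zero term, $N/2\le j\le4N$ and $\ell N/4<k\le16\ell N$.

\subsection{Evaluation modulo $j$}
Fix $j$. Summing over $k$ is the same as summing over $0<h\le H$ with $j\mid\ell mn+h$. We apply Lemma \ref{congruence} with $q=j$, $Y=2\ell N$, $\xi=0$ and
\[
\alpha_{\ell m}=a_mK_0\Big(\log\frac mj\Big),\qquad\beta_n=\overline{a_nK_0\Big(\log\frac nj\Big)} .
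\]
Here and below, $\alpha$ vanishes off the multiples of $\ell$. The main term is $H|g(j)|^2/j$. Summing the error terms over $j$ by means of \eqref{square}, we obtain
\begin{equation}\label{first}
\Sigma=H\sum_j\omega\Big(\frac jN\Big)\frac{|g(j)|^2}j+O\big(H^{1/2}\ell NRT^\varepsilon\big).
\end{equation}

\subsection{Evaluation modulo $k$}
Now we fix $k$ and eliminate $j=(\ell mn+h)/k$. The variable $h$ runs over $0<h\le H$ with $k\mid\ell mn+h$. The roles of $m$ and $n$ are exchanged, because
\[
\frac mj=\frac k{\ell n}\Big(1+\frac h{\ell mn}\Big)^{-1},\qquad\frac nj=\frac k{\ell m}\Big(1+\frac h{\ell mn}\Big)^{-1}.
\]
Thus the factor that multiplies $a_m\overline{a_n}$ in $\Sigma$ equals
\begin{equation}\label{factor}
\iint w_0(t)\overline{w_0(t')}\Big(\frac k{\ell n}\Big)^{it}\Big(\frac k{\ell m}\Big)^{-it'}\Phi\Big(\frac tT,\frac{t'}T,\frac mN,\frac nN,\frac k{\ell N},\frac hH\Big)\dd t\dd t',
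\end{equation}
where
\[
\Phi(u_1,\dots,u_6)=\omega\Big(\frac{u_3u_4+u_6/T}{u_5}\Big)\exp\Big(-i(u_1-u_2)\,T\log\Big(1+\frac{u_6}{Tu_3u_4}\Big)\Big).
\]

Only the values of $\Phi$ on the box $[-2,2]^2\times[1,2]^2\times[1/4,16]\times[0,1]$ matter. On a fixed neighborhood of this box $\Phi$ is smooth, and each of its derivatives is bounded independently of $T$. We multiply $\Phi$ by a fixed smooth cutoff and expand it in a Fourier series of period $8\pi$. On the box this gives
\[
\Phi(u)=\sum_{\nu\in\frac14\mathbb{Z}^6}C_\nu e^{i\nu\cdot u},\qquad\sum_\nu(1+|\nu|)|C_\nu|\ll1 .
\]
Inserting this in \eqref{factor} separates the variables. We get $\Sigma=\sum_\nu C_\nu\Sigma_\nu$, where
\[
\Sigma_\nu=\sum_{\ell N/4<k\le16\ell N}e^{i\nu_5k/(\ell N)}\sum_{m,n}\alpha^{(k)}_{\ell m}\beta^{(k)}_n\sum_{\substack{0<h\le H\\ k\mid\ell mn+h}}e^{i\nu_6h/H}
\]
and
\begin{align*}
\alpha^{(k)}_{\ell m}&=a_me^{i\nu_3m/N}\,\overline{K_0\Big(\log\frac k{\ell m}-\frac{\nu_2}T\Big)},\\
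\beta^{(k)}_n&=\overline{a_n}\,e^{i\nu_4n/N}K_0\Big(\log\frac k{\ell n}+\frac{\nu_1}T\Big).
\end{align*}

We apply Lemma \ref{congruence} with $q=k$, $Y=2\ell N$ and $\xi=\nu_6$. By Cauchy--Schwarz and \eqref{square}, we have $\sum_k\|\alpha^{(k)}\|\|\beta^{(k)}\|\ll\ell NRT^\varepsilon$. Put $A_k=\sum_m\alpha^{(k)}_{\ell m}$ and $B_k=\sum_n\beta^{(k)}_n$. Then
\begin{equation}\label{Snu}
|\Sigma_\nu|\le H\sum_{\ell N/4<k\le16\ell N}\frac{|A_kB_k|}k+O\big((1+|\nu|)H^{1/2}\ell NRT^\varepsilon\big).
\end{equation}

We bound the main term by duality. Let $\widetilde D(t)=\sum_na_ne^{-i\nu_4n/N}n^{it}$. Then
\[
B_k=\int w_0(t)e^{i\nu_1t/T}\ell^{-it}\,\overline{\widetilde D(t)}\,k^{it}\dd t .
\]
Let $(b_k)$ be any sequence supported on $(Y,2Y]$ with $\|b\|\le1$. By Cauchy--Schwarz and two applications of \eqref{enlarged},
\[
\Big|\sum_kb_kB_k\Big|\le\int|w_0(t)||\widetilde D(t)|\Big|\sum_kb_kk^{it}\Big|\dd t\le4\big(\Lambda(N)\Lambda(Y)\big)^{1/2}.
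\]
Hence $\sum_{Y<k\le2Y}|B_k|^2\le16\Lambda(N)\Lambda(Y)$. The same bound holds for $A_k$, since $\overline{A_k}$ has the same form as $B_k$. The range of $k$ in \eqref{Snu} consists of six intervals $(Y,2Y]$ with $Y\ge\ell N/4$. Summing over $\nu$, we conclude that
\begin{equation}\label{second}
\Sigma\ll H\Lambda(N)\Lambda^*\Big(\frac{\ell N}4\Big)+H^{1/2}\ell NRT^\varepsilon .
\end{equation}

We now compare \eqref{first} with \eqref{second}. Since $R\le H^{1/2}$, we find that
\[
\sum_{N<j\le2N}|g(j)|^2\ll N\Lambda(N)\Lambda^*\Big(\frac{\ell N}4\Big)+\ell N^2T^\varepsilon .
\]
We combine this with \eqref{sparsepart}, \eqref{peaks} and \eqref{dual}, and take the supremum over $w$ and $D$. The result is
\[
\Lambda(N)\ll\Big(N\Lambda(N)\Lambda^*\Big(\frac{\ell N}4\Big)\Big)^{1/2}+\ell^{1/2}NT^\varepsilon .
\]
As $\Lambda(N)$ is finite, Lemma \ref{recursion} follows. \qed

\subsection{The large value estimate}

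\begin{lemma}\label{continuous}
Let $N\ge1$ and $T\ge2$. For every measurable set $E\subset[-T,T]$,
\[
\int_E|D(t)|^2\dd t\ll T^\varepsilon\Big(N+|E|^{1/2}\big(NT^{1/2}+T\big)^{1/2}\Big)G .
\]
\end{lemma}

\begin{proof}
Suppose first that $N<T^{1/2}$. Then \eqref{MVT} for $D^2$ and the divisor bound give $\int_{-T}^T|D|^4\ll T^{1+\varepsilon}G^2$, and Cauchy--Schwarz finishes the proof.

Now let $N\ge T^{1/2}$. Take $R=NT^{-1/2}$ and $\ell=4\lceil T^\varepsilon\rceil$, with $\varepsilon<1$ fixed. The function $\Lambda^*$ is non-increasing. So Lemma \ref{recursion} for lengths up to $T$, together with \eqref{base} for greater lengths, gives
\[
\Lambda^*(Y)\le C_\varepsilon\big(T^{2\varepsilon}+\Lambda^*(YT^\varepsilon)\big)\qquad\text{for all }Y\ge N .
\]
We iterate this $\lceil1/\varepsilon\rceil$ times and use \eqref{base} once more. We obtain $\Lambda(N)\ll NT^{2\varepsilon}$.

Finally, let $w$ equal $\min\{1,(R/|E|)^{1/2}\}$ on $E$ and vanish elsewhere. Then $w\in\mathcal{W}$, and so
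\[
\int_E|D|^2\le\big(1+(|E|/R)^{1/2}\big)\Lambda(N)G\ll T^{2\varepsilon}\big(N+|E|^{1/2}N^{1/2}T^{1/4}\big)G.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $F(t)=N^{-it}D(t)$. Then $N^{it}F'(t)$ is a polynomial \eqref{poly} whose coefficients are at most $|a_n|$ in modulus. For each $t_0\in W$ we have
\[
|F(t_0)|^2\ll\int_{|t-t_0|\le1/2}\big(|F(t)|^2+|F'(t)|^2\big)\dd t .
\]
Let $E$ be the union of these intervals, so that $|E|=|W|$. Lemma \ref{continuous}, with $T+1$ in place of $T$, gives
\[
|W|V^2\ll T^\varepsilon\Big(N+|W|^{1/2}\big(NT^{1/2}+T\big)^{1/2}\Big)G .
\]
The theorem follows on solving for $|W|$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}
Fix a small $\eta>0$. If $\sigma<1/2+\eta$, the exponent in the theorem is at least $1-2\eta$, and we use $N_\pi(\sigma,T)\ll T\log T$. Otherwise let $N$ and $W$ be as in Lemma \ref{reduction}. Since $N\ge T^{1/2}$, the last term of Theorem \ref{main2} is at most the middle one. That theorem and \eqref{MVT} therefore give
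\begin{equation}\label{final}
|W|\ll T^\varepsilon\Big(N^{2-2\sigma}+\min\big\{TN^{1-2\sigma},\,T^{1/2}N^{3-4\sigma}\big\}\Big).
\end{equation}
The first term is $O(T^{2-2\sigma+\varepsilon})$.

If $\sigma\ge3/4$, then $T^{1/2}N^{3-4\sigma}\le T^{2-2\sigma}$, again because $N\ge T^{1/2}$.

If $\sigma<3/4$, the first entry of the minimum decreases with $N$ and the second increases. They agree at $N=T^{1/(4-4\sigma)}$, where both equal $T^{(5-6\sigma)/(4-4\sigma)}$. By \eqref{identities}, this quantity lies between $T^{2(1-\sigma)}$ and $T^{9(1-\sigma)/4}$.

We insert these bounds in Lemma \ref{reduction}. As $\eta$ is arbitrary, the theorem follows. \qed

\appendix
\section{The mean values of order $2\le p\le4$}\label{mean}

In this appendix we prove Theorem \ref{main3}. Throughout, $G=1$, so that $|D|^2\le N$.

\subsection{The upper bound}
If $N\ge T$, then \eqref{MVT} gives $\int_0^T|D|^p\ll N^{p/2}$. So assume that $N<T$, and put $U_0=1+NT^{-1/2}$. By \eqref{MVT}, the set where $|D|^2\le U_0$ contributes $O(TU_0^{p/2-1})$.

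For $U_0\le U\le N$, let $E_U$ be the set of $t\in[0,T]$ with $U<|D(t)|^2\le2U$. Lemma \ref{continuous} gives
\[
|E_U|\ll T^\varepsilon\big(NU^{-1}+TU_0U^{-2}\big).
\]
Since $2\le p\le4$, it follows that
\[
U^{p/2}|E_U|\ll T^\varepsilon\big(N^{p/2}+TU_0^{p/2-1}\big).
\]
We sum over $O(\log T)$ dyadic values of $U$. As $TU_0^{p/2-1}\ll T+T^{3/2-p/4}N^{p/2-1}$, we obtain $M_p(N,T)\ll T^\varepsilon B_p$.

\subsection{The lower bound}
A polynomial with a single term shows that $M_p\ge T$. The choice $a_n=N^{-1/2}$ gives $|D(t)|\gg N^{1/2}$ on $[0,1]$, so that $M_p\gg N^{p/2}$.

The third term of $B_p$ is $O(T)$ unless $N\ge10T^{1/2}$. In that case we use Bourgain's example \cite{Bourgain}. Let $J=\lfloor N/(10T^{1/2})\rfloor$. Put $a_n=J^{-1/2}$ for $N<n\le N+J$ and $a_n=0$ otherwise. Suppose that $t=2\pi Nr+s\in[0,T]$, with $r\in\mathbb{Z}$ and $0\le s\le T^{1/2}$. For $1\le j\le J$ we have
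\[
\Big|t\log\Big(1+\frac jN\Big)-2\pi rj\Big|\le\frac{sJ}N+\frac{TJ^2}{2N^2}<\frac15 .
\]
Hence $|D(t)|\gg J^{1/2}$. These $t$ form a set of measure $\gg T^{3/2}/N$. Therefore
\[
M_p(N,T)\gg T^{3/2}N^{-1}J^{p/2}\gg T^{3/2-p/4}N^{p/2-1},
\]
which completes the proof of Theorem \ref{main3}. \qed

\begin{remark}\label{limit}
Fix $1/2<\sigma<3/4$ and take $N\asymp T^{1/(4-4\sigma)}$ in the last example. Multiply the coefficients by $N^{1/2}$, so that $G=N$. Then $|D(t)|\gg N^\sigma$ on a $1$-spaced set of $\gg T^{3/2}/N\asymp T^{(5-6\sigma)/(4-4\sigma)}$ points. So \eqref{final} is sharp at the critical length. To improve Theorem \ref{main1} in this range by way of Lemma \ref{reduction}, one must use more about the coefficients than their $\ell^2$ norm.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Alpoge} L.~Alp\"oge, with Claude, proof of the Riemann hypothesis for Dirichlet $L$-functions, note and Lean formalization, November 2026. For an exposition see \emph{The Alp\"oge--Claude proof of the Riemann hypothesis}, arXiv:2612.09198.

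\bibitem{Bourgain} J.~Bourgain, \emph{Remarks on Montgomery's conjectures on Dirichlet sums}, in: Geometric aspects of functional analysis (1989--90), Lecture Notes in Math. 1469, Springer, 1991, 153--165.

\bibitem{CDV} B.~Chen, G.~Debruyne, J.~Vindas, \emph{On the density hypothesis for $L$-functions associated with holomorphic cusp forms}, arXiv:2310.14797.

\bibitem{Cossaboom} C.~H.~Cossaboom, \emph{Zero density estimates for $\GL_2$ automorphic $L$-functions}, arXiv:2609.27715.

\bibitem{DFI} W.~Duke, J.~Friedlander, H.~Iwaniec, \emph{Bilinear forms with Kloosterman fractions}, Invent. Math. \textbf{128} (1997), 23--43.

\bibitem{GM} L.~Guth, J.~Maynard, \emph{New large value estimates for Dirichlet polynomials}, arXiv:2405.20552.

\bibitem{HT} G.~Hal\'asz, P.~Tur\'an, \emph{On the distribution of roots of Riemann zeta and allied functions, I}, J. Number Theory \textbf{1} (1969), 121--137.

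\bibitem{HB} D.~R.~Heath-Brown, \emph{A large values estimate for Dirichlet polynomials}, J. London Math. Soc. (2) \textbf{20} (1979), 8--18.

\bibitem{HBquad} D.~R.~Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995), 235--275.

\bibitem{Ingham} A.~E.~Ingham, \emph{On the difference between consecutive primes}, Quart. J. Math. Oxford \textbf{8} (1937), 255--266.

\bibitem{Ivic} A.~Ivi\'c, \emph{On zeta-functions associated with Fourier coefficients of cusp forms}, in: Proceedings of the Amalfi Conference on Analytic Number Theory (Maiori, 1989), Univ. Salerno, 1992, 231--246.

\bibitem{IK} H.~Iwaniec, E.~Kowalski, \emph{Analytic number theory}, Amer. Math. Soc. Colloq. Publ. 53, 2004.

\bibitem{Liu} B.~Liu, \emph{On a complete written proof of the Generalized Riemann Hypothesis for Dirichlet $L$-functions}, arXiv:2611.38136.

\bibitem{Montgomery} H.~L.~Montgomery, \emph{Topics in multiplicative number theory}, Lecture Notes in Math. 227, Springer, 1971.

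\bibitem{Ten} H.~L.~Montgomery, \emph{Ten lectures on the interface between analytic number theory and harmonic analysis}, CBMS Regional Conf. Ser. in Math. 84, Amer. Math. Soc., 1994.

\bibitem{Pintz} J.~Pintz, \emph{A consequence of the classical Lindel\"of Hypothesis for the density of zeros of general Dirichlet series}, arXiv:2611.34587.

\end{thebibliography}

\end{document}
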